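\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Teo}{Theorem}
\newtheorem{Lema}{Lemma}[section]
\newtheorem{Prop}[Lema]{Proposition}
\newtheorem{Conj}{Conjecture}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lema]{Definition}

\newcommand*{\comp}[1]{\mathcal{C}(#1)}
\newcommand*{\nons}[1]{\mathcal{N}(#1)}
\newcommand*{\gs}[1]{\mathcal{G}(#1)}
\newcommand*{\full}[1]{\mathcal{F}(#1)}
\newcommand*{\Aut}[1]{\mathrm{Aut}(#1)}
\newcommand*{\MCG}[1]{\mathrm{MCG}^{*}(#1)}
\DeclareMathOperator{\acl}{acl}

\title{Ivanov's metaconjecture for graphs of curves\\ on infinite type surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be an orientable surface of infinite type and genus at least $3$, with an arbitrary space of ends. Let $X$ be \emph{any} connected graph whose vertices are curves in $S$ and on which the extended mapping class group $\MCG{S}$ acts with finitely many orbits of edges. We show that $\Aut{X}=\MCG{S}$, and that every isomorphism between two such graphs is induced by a homeomorphism. Nothing is assumed about the types of the curves or the rule that defines the edges. The result extends to a large class of graphs with infinitely many orbits of edges, and it holds in every genus if all curves are vertices. The proof recovers the surface from the algebraically closed subsets of $X$, by means of partial Dehn twists in an ultrapower of $X$.
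\end{abstract}

\section{Introduction}

Ivanov \cite{Iv1} proved that, apart from a few small cases, the automorphisms of the curve graph of a surface of finite type come from homeomorphisms. His \emph{metaconjecture} \cite{Iv2} predicts the same for every sufficiently rich object naturally attached to a surface. For surfaces of infinite type, the first instances are due to Hern\'andez Hern\'andez and Valdez \cite{HV}, who treated three graphs:
\begin{enumerate}
\item The \emph{curve graph} $\comp{S}$, in which two curves are joined if they are disjoint.
\item The \emph{nonseparating curve graph} $\nons{S}$, the full subgraph of $\comp{S}$ on the nonseparating curves.
\item The \emph{Schmutz graph} $\gs{S}$, in which two nonseparating curves are joined if they intersect once.
\end{enumerate}
They assumed that every end of $S$ carries genus, and expected this to be unnecessary. For $\comp{S}$ the assumption was removed in \cite{HMV} and \cite{BDR}. These arguments, like those of Irmak \cite{Ir} and Schmutz Schaller \cite{Sch} in finite type, depend on the particular graph. The purpose of this article is to give one argument for all graphs of this kind.

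A \emph{graph of curves} on $S$ is a simplicial graph $X$ whose vertices form a nonempty set of curves in $S$, and whose vertex and edge sets are invariant under all Dehn twists. If $X$ is invariant under the extended mapping class group, there is a natural map
\[
\Psi_{X}:\MCG{S}\longrightarrow\Aut{X}.
\]

\begin{Teo}\label{T:cocompact}
Let $S$ be a surface of infinite type whose genus, finite or infinite, is at least $3$. Let $X$ be a connected graph of curves on which $\MCG{S}$ acts with finitely many orbits of edges. Then $\Psi_{X}$ is an isomorphism.
\end{Teo}

Many natural graphs have infinitely many orbits of edges, so we work with a larger class. We call a graph of curves \emph{admissible} if it is connected, adjacent curves have uniformly bounded intersection number, and a mild finiteness condition holds (definition \ref{D:adm}). The last condition is automatic in the setting of theorem \ref{T:cocompact}. It is also automatic if disjoint vertices are always adjacent, if all vertices are nonseparating, or if every vertex intersects one of its neighbours.

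\begin{Teo}\label{T:main}
Let $X$ and $X'$ be admissible graphs of curves on surfaces $S$ and $S'$ of infinite type and genus at least $3$. Then every isomorphism $X\to X'$ is induced by a homeomorphism $S\to S'$, which is unique up to isotopy.
\end{Teo}

Thus the abstract graph determines the surface, the set of curves used as vertices, and the rule for the edges. In low genus we prove the following.

\begin{Teo}\label{T:anygenus}
Theorem \ref{T:main} holds for surfaces of infinite type of any genus, provided that every curve in $S$ is a vertex of $X$ and every curve in $S'$ is a vertex of $X'$.
\end{Teo}

\begin{Cor}\label{C:examples}
Let $S$ be of infinite type. The map $\Psi_{X}$ is an isomorphism in each of the following cases.
\begin{enumerate}
\item $S$ has genus at least $3$, and $X$ is $\nons{S}$ or $\gs{S}$.
\item $S$ has genus at least $3$, and $X$ is a connected $\MCG{S}$-invariant full subgraph of $\comp{S}$.
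\item $X$ is the $k$-curve graph, in which two curves are joined if they intersect at most $k$ times. Here $S$ and $k\geq 0$ are arbitrary.
\item $S$ is the sphere or the plane minus a Cantor set, and $X$ is a connected graph of curves on which $\MCG{S}$ acts with finitely many orbits of edges.
\end{enumerate}
\end{Cor}

Part (1) completes the extension to planar ends expected in \cite{HV}. In genus at least $3$, theorem \ref{T:main} also applies, whenever they are connected, to the graphs of separating curves used in the coarse geometry of big mapping class groups \cite{DFV,SC2}. Neither connectivity nor the bound on intersection numbers can be dropped (\S\ref{S:counter}). We do not treat graphs whose vertices are multicurves, and the general case of genus at most $2$ remains open.

The proof rests on the sets $X_{c}$ of vertices disjoint from a curve $c$. We show that, for nonseparating $c$, the set $X_{c}$ is a maximal proper algebraically closed subset of the abstract graph $X$, and we deduce that isomorphisms permute sets of this form. There are two new tools. One is that the vertices intersecting a given curve always span a connected subgraph (\S\ref{S:conn}). The other is a family of automorphisms of an ultrapower of $X$ that act as a Dehn twist on one part and as the identity on the rest (\S\ref{SS:twists}). As Ivanov asked, the last step is a reduction to the curve graph, for which we use \cite{HMV,BDR}.

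The closest earlier general results are those of Brendle and Margalit \cite{BM} and McLeay \cite{Mc1} on complexes of regions. They concern surfaces of finite type, edges given by disjointness, and complexes having a sufficiently small vertex. The $k$-curve graph of a finite type surface that is large compared with $k$ is treated in \cite{AAC}. For infinite type we refer also to \cite{SC1} on loop and arc graphs, and to \cite{Mc2} on the Cantor tree. Model theory was brought to the metaconjecture by Disarlo, Koberda and de la Nuez Gonz\'alez \cite{DKN}, who proved that curve graphs of finite type surfaces are $\omega$-stable. Stability fails in our setting, since the curve graph of an infinite genus surface contains the random graph \cite{BG}, and we use only elementary model theory.

\section{Preliminaries}

\subsection{Curves and subsurfaces}

The surfaces $S$ and $S'$ are connected, orientable, without boundary and of infinite type. A \emph{curve} is an isotopy class of simple closed curves that bound neither a disc nor a once-punctured disc. A curve $a$ \emph{crosses} $b$ if $i(a,b)>0$ and \emph{misses} $b$ otherwise. The Dehn twist about $a$ is $T_{a}$.

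Subsurfaces are connected and bounded by finitely many curves; $S$ itself is allowed. A \emph{curve in} a subsurface $Y$ is always nonperipheral in $Y$. A curve \emph{meets} $Y$ if it crosses some curve in $Y$. The \emph{sides} of a curve are the one or two components of the complement of an open annulus around it. A finite type subsurface is \emph{principal} if its boundary curves separate $S$ and its complementary components have infinite type. Any finite set of curves consists of curves in some principal subsurface.

We use the following standard facts.
\begin{itemize}
\item[(S1)] Suppose $Y$ contains a curve. Then every curve in $Y$, and every curve crossing $\partial Y$, meets $Y$. If $Y$ has finite type, there is a finite set of curves in $Y$ such that every curve meeting $Y$ crosses one of them. Only finitely many curves in $Y$ intersect each of them at most a given number of times.
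\item[(S2)] Given finitely many curves that meet $Y$, some curve in $Y$ crosses all of them.
\item[(S3)] If $K$ has finite type, every family of curves has a finite subfamily that is missed by the same curves in $K$.
\item[(S4)] \cite[Proposition 3.4]{FM} If $a_{1},\dots,a_{m}$ are disjoint, $M=T_{a_{1}}\cdots T_{a_{m}}$ and $n\geq1$, then
\[
i(M^{n}b,c)\;\geq\; n\sum_{j} i(a_{j},b)\,i(a_{j},c)-i(b,c).
\]
\end{itemize}
Facts (S2) and (S4) give the next lemma, which we refer to as \emph{bending}.

\begin{Lema}\label{L:bend}
Let $Y_{1},\dots,Y_{m}$ be disjoint subsurfaces, let $e_{j}$ be a curve meeting $Y_{j}$, and let $F$ be a finite set of curves. There are curves $a_{j}$ in $Y_{j}$ such that $g=(T_{a_{1}}\cdots T_{a_{m}})^{n}$ satisfies $i(gv,e_{j})\to\infty$ as $n\to\infty$, whenever $v\in F$ meets $Y_{j}$. Curves that meet no $Y_{j}$ are fixed by $g$.
\end{Lema}

Let $W$ be a finite type subsurface containing a curve, or an annulus around a curve. We write $\pi_{W}$ and $d_{W}$ for the subsurface projection and its distance \cite{MM}. A curve \emph{cuts} $W$ if its projection is nonempty. For the annulus around $e$ we write $d_{e}$. We need two properties.
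\begin{itemize}
\item[(P1)] If $a$ and $b$ cut $W$, then $d_{W}(a,b)$ is bounded by a function of $i(a,b)$ that does not depend on $W$.
\item[(P2)] For each finite type $K$ and each $R$ there is $R'$ with the following property. If $a$ and $b$ are curves in $K$ and $d_{W}(a,b)\leq R$ for all $W\subseteq K$ cut by both, then $i(a,b)\leq R'$.
\end{itemize}
Property (P2) follows from the Choi--Rafi formula for curves \cite[Theorem 2.10]{Wa}. Finally, we use the rigidity of the curve graph.

\begin{Teo}[\cite{HMV,BDR}]\label{T:HMV}
Every isomorphism $\comp{S}\to\comp{S'}$ is induced by a homeomorphism $S\to S'$, which is unique up to isotopy.
\end{Teo}

\subsection{Graphs of curves}

Let $X$ be a graph of curves. We use the same letter for its vertex set, and a set of vertices is called connected if it spans a connected subgraph. The set of neighbours of $x$ is $N(x)$. For a curve $c$ put
\[
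X_{c}=\{x\in X: x\text{ misses }c\},\qquad X^{c}=\{x\in X: x\text{ crosses }c\}.
\]
By bending in $S$, any finite set of curves is crossed by a single vertex. A \emph{hole} of a vertex $x$ is a side of $x$ that contains a curve and is met by no neighbour of $x$.

\begin{Def}[\sc Admissible graphs]\label{D:adm}
A graph of curves $X$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $X$ is connected.
\item[(A2)] There is $k$ such that $i(x,y)\leq k$ whenever $x$ and $y$ are adjacent.
\item[(A3)] For each hole $Q$ of a vertex $x$ there is a finite set $A\subseteq N(x)$ such that every vertex in $Q$ adjacent to all of $A$ is adjacent to all of $N(x)$.
\end{itemize}
\end{Def}

\begin{Lema}\label{L:adm}
A connected graph of curves $X$ satisfies (A3) in each of these cases:
\begin{enumerate}
\item $\MCG{S}$ acts on $X$ with finitely many orbits of edges;
\item distinct disjoint vertices are always adjacent;
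\item every hole has finite type. In particular this holds if each vertex is nonseparating or crosses one of its neighbours.
\end{enumerate}
\end{Lema}
\begin{proof}
Let $Q$ be a hole of $x$. Since $x$ has a neighbour, $x$ is separating and all its neighbours are curves in the other side $R$. This also proves the last sentence of (3).

In case (1), let $A$ represent the orbits in $N(x)$ of the orientation-preserving stabilizer of $x$. Each element of this stabilizer preserves $Q$. It therefore agrees on the curves in $R$ with a mapping class supported in $R$, and the latter fixes every curve in $Q$. So $A$ is as required. In case (2) there is no vertex in $Q$. In case (3), the group generated by twists in $Q$ fixes $N(x)$ pointwise and has finitely many orbits of vertices in $Q$. For each orbit that is not adjacent to all of $N(x)$, put in $A$ one neighbour of $x$ to which it is not adjacent.
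\end{proof}

\begin{Def}[\sc Full curves]
A curve $c$ is \emph{full} for $X$ if every curve other than $c$ is crossed by some vertex of $X_{c}$. We denote by $\full{X}$ the full subgraph of $\comp{S}$ on the full curves.
\end{Def}

The set of full curves is invariant under twists. If $c$ is full then $X_{c}$ is infinite, by bending. If all curves are vertices, then all curves are full.

\begin{Lema}\label{L:full}
\begin{enumerate}
\item If $S$ has genus at least $3$, every nonseparating curve is full.
\item If $X_{e}=X_{e_{1}}$ and this set is infinite, then $e=e_{1}$.
\end{enumerate}
\end{Lema}
\begin{proof}
(1) Every vertex misses some nonseparating curve other than itself, and the group generated by twists is transitive on nonseparating curves. So for a nonseparating $c$ there is a vertex $z\neq c$ in $X_{c}$. Both $z$ and any given curve $e\neq c$ meet the only side of $c$. Bending $z$ in that side gives a vertex of $X_{c}$ crossing $e$.

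(2) Take $z\in X_{e}\setminus\{e,e_{1}\}$. It is a curve in a side $Y$ of $e$ and in a side $Y_{1}$ of $e_{1}$. By bending, $e_{1}$ does not meet $Y$ and $e$ does not meet $Y_{1}$. If $e_{1}\neq e$, then $e_{1}$ is a curve in the other side of $e$. But then $e$ is a curve in $Y_{1}$, a contradiction.
\end{proof}

\subsection{Algebraic closure and partial twists}\label{SS:twists}

Let $X$ be admissible. We regard it as a countable first order structure whose only relation is adjacency; see \cite{Ma} for the notions used here. For $B\subseteq X$, the \emph{algebraic closure} $\acl(B)$ is the union of the finite subsets of $X$ that are definable with parameters in $B$. We say that $B$ is \emph{closed} if $\acl(B)=B$.

Fix a nonprincipal ultrafilter on $\mathbb{N}$. Limits, and the words ``for most $n$'', refer to it. The ultrapower $X^{*}$ consists of the sequences $u=(u_{n})$ of vertices, identified when they agree for most $n$. It is an $\aleph_{1}$-saturated elementary extension of $X$. We say that $u$ crosses a curve $a$ if $u_{n}$ does for most $n$. A \emph{conjugate} of $x\in X$ over $B$ is an element of $X^{*}$ that satisfies the same formulas as $x$ with parameters in $B$. The following facts are standard.
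\begin{itemize}
\item[(M1)] The operator $\acl$ commutes with isomorphisms, $\acl(B)$ is closed, and each element of $\acl(B)$ lies in the closure of a finite subset of $B$.
\item[(M2)] If $x\notin\acl(B)$, then $x$ has a conjugate over $B$ in $X^{*}\setminus X$. For every conjugate $u$ there is an elementary embedding $\varphi:X\to X^{*}$ that fixes $B$ pointwise and sends $x$ to $u$.
\item[(M3)] If $x\in\acl(B)$, $\varphi:X\to X^{*}$ is elementary, and $\sigma\in\Aut{X^{*}}$ fixes $\varphi(B)$ pointwise, then $\varphi(x)$ has a finite orbit under $\sigma$.
\end{itemize}

\begin{Lema}\label{L:closed}
Each $X_{e}$ is a proper closed subset of $X$. The closure of a finite set consists of curves in a fixed finite type subsurface.
\end{Lema}
\begin{proof}
The twist $T_{e}$ fixes $X_{e}$ pointwise and has infinite orbits on the nonempty set $X^{e}$, so (M3) gives the first claim. If $A$ consists of curves in a principal subsurface $K$, then $\acl(A)\subseteq X_{e}$ for every curve $e$ in a component of $S\setminus K$. Hence $\acl(A)$ consists of curves in $K$ and boundary curves of $K$.
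\end{proof}

\begin{Def}[\sc Twisting sets]\label{D:tw}
A \emph{twisting set along a curve $e$} is a set $C\subseteq X^{*}\setminus X$ such that:
\begin{itemize}
\item[(i)] some automorphism of $X^{*}$ fixes every point outside $C$ and has only infinite orbits in $C$;
\item[(ii)] if $v\in C$ and $a$ is a curve with $\lim i(a,v_{n})<\infty$, then $a$ misses $e$.
\end{itemize}
\end{Def}

By (A2) and (ii), a vertex of $X$ adjacent to an element of $C$ misses $e$. By (M3) and (i), if $\varphi:X\to X^{*}$ is elementary and fixes $Z\subseteq X$ pointwise, then
\begin{equation}\label{E:spread}
x\in\acl(Z\cup\{p_{1},\dots,p_{m}\})\ \text{ and }\ \varphi(x)\in C\quad\Longrightarrow\quad \varphi(p_{j})\in C\ \text{ for some }j.
\end{equation}

\begin{Lema}\label{L:tw}
Let $u=(u_{n})\in X^{*}$.
\begin{enumerate}
\item If $b$ and $u$ cross $e$ and $d_{e}(b,u_{n})\to\infty$, then $u$ lies in a twisting set along $e$.
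\item If $u\notin X$ and the $u_{n}$ are curves in a finite type subsurface $K$, then $u$ lies in a twisting set along a curve $e$ in $K$ that crosses some $u_{m}$.
\end{enumerate}
\end{Lema}
\begin{proof}
In both cases there are a curve $b$ and subsurfaces or annuli $W_{n}$ with $d_{W_{n}}(b,u_{n})\to\infty$. In case (1) take the annulus around $e$. In case (2), (S1) gives a curve $b$ in $K$ with $i(b,u_{n})\to\infty$, and (P2) gives $W_{n}\subseteq K$. Let $e_{n}$ be the core of $W_{n}$ if $W_{n}$ is an annulus, and a curve of $\pi_{W_{n}}(b)$ otherwise. Put
\[
C=\{v\in X^{*}: v_{n}\text{ cuts }W_{n}\text{ for most }n,\text{ and }d_{W_{n}}(b,v_{n})\to\infty\}.
\]
Then $u\in C$. By (P1), $C$ is disjoint from $X$, and if $v\in C$ then $v_{n}$ crosses $e_{n}$ for most $n$.

The sequence $T=(T_{e_{n}})$ is an automorphism of $X^{*}$. It preserves $C$, because $T_{e_{n}}^{\pm1}$ changes $d_{W_{n}}(b,\cdot)$ by a bounded amount, and its orbits in $C$ are infinite. Let $\sigma$ be equal to $T$ on $C$ and to the identity elsewhere. Suppose that $v\in C$ is adjacent to $w\notin C$. By (A2) and (P1), $w_{n}$ does not cut $W_{n}$ for most $n$. Thus $Tw=w$, and $\sigma^{\pm1}$ agrees with $T^{\pm1}$ on the edge $vw$. It follows that $\sigma$ is an automorphism, which proves (i).

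Suppose that $v\in C$ and that $\lim i(a,v_{n})<\infty$. If $a$ crossed $e_{n}$ for most $n$, its projection to $W_{n}$ would stay at bounded distance from those of both $b$ and $v_{n}$. So $a$ belongs to the family $F$ of curves that miss $e_{n}$ for most $n$. This proves (ii) in case (1), where $e_{n}=e$. In case (2), let $F_{0}\subseteq F$ be the finite subfamily given by (S3). For most $m$, the curve $e_{m}$ crosses $u_{m}$ and misses $F_{0}$, hence misses all of $F$. Take $e=e_{m}$ for one such $m$.
\end{proof}

\section{The vertices that cross a curve}\label{S:conn}

This section is devoted to the following result, in which the genus is arbitrary.

\begin{Teo}\label{T:conn}
If $X$ is a connected graph of curves, then $X^{e}$ is connected for every curve $e$.
\end{Teo}

We use Wright's theorem \cite[Theorem 1.1]{Wr}: if $K$ has genus $g$ and $n$ punctures, with $3g-3+n\geq4$, then every sphere in the curve graph $\comp{K}$ spans a connected subgraph. Hence so do the curves at distance at least $R$ from a given curve. Connectivity of such sets was used for rigidity by Rafi and Schleimer \cite{RS}. Our use of generators follows Putman \cite{Pu}.

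\begin{proof}
Let $x,x'\in X^{e}$. Choose a principal subsurface $K_{0}$ of complexity at least $4$ such that $e$ and the vertices of some path from $x$ to $x'$ are curves in $K_{0}$. Each component $D$ of $S\setminus K_{0}$ has at least five ends or infinite genus. So it contains a sphere $P_{D}$ with six holes (boundary curves or punctures), one of which is $\partial D$. Call the other five the \emph{outer} holes. Put $K=K_{0}\cup\bigcup_{D}P_{D}$. Let $\Gamma$ be the group generated by the twists about curves in $K$ and boundary curves of $K$. Let $X^{K}$ be the set of vertices that meet $K$.

\medskip\noindent\emph{Step 1: $x'$ and the orbit $\Gamma x$ lie in one component of $X^{K}$.}
The group $\Gamma$ is generated by twists about curves that either lie in some $P_{D}$ (possibly peripherally), or intersect each $P_{D}$ in at most one arc. To see this, place the holes of $K$ in a row, those of each $P_{D}$ consecutively, and take the standard generators. If $K$ is planar, these are curves around two holes \cite[\S9.3]{FM}. Otherwise they are the Humphries curves and curves passing between consecutive holes \cite[\S4.4]{FM}, \cite{LP}.

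We may assume that each of these arcs splits the outer holes into two and three. Indeed, suppose an arc of a generator $a$ separates hole $1$ from holes $2,\dots,5$. The lantern relation expresses $T_{a}$ through twists about curves lying in $P_{D}$ and about the three curves obtained by sliding that arc over hole $2$, over hole $3$, and over both. These three curves agree with $a$ outside $P_{D}$, so we can treat the $P_{D}$ one at a time.

Since $\Gamma$ preserves $X^{K}$, it suffices to join $x$ to $T_{a}x$ in $X^{K}$ for each generator $a$ that crosses $x$. Let $K_{1}$ be the union of $K_{0}$ and a regular neighbourhood of $a$. By our choice of generators, every boundary curve of $K_{1}$ is a curve in $K$. Hence a curve that does not meet $K$ is a curve in some component $Y$ of $S\setminus K_{1}$. For each component $Y$ that contains a curve, choose a curve $e_{Y}$ in $K$ crossing $\partial Y$. Take any path from $x$ to $T_{a}x$ and bend it in these components. Its endpoints are fixed. A vertex that met some $Y$ now crosses $e_{Y}$, and the remaining vertices are fixed and meet $K$. So the new path lies in $X^{K}$. Finally, $x'$ is joined to $x$ in $X^{K}$ by the choice of $K_{0}$.

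\medskip\noindent\emph{Step 2: there is $R$ such that the vertices $gx$, with $g\in\Gamma$ and $d_{K}(gx,e)\geq R$, lie in one component of $X^{e}$.}
The group $\Gamma$ acts on $\comp{K}$ with finitely many orbits of edges and finitely generated vertex stabilizers. Choose a finite set $\mathcal{B}\ni x$ of curves in $K$ whose translates contain every edge of $\comp{K}$. Choose a finite symmetric set $\Sigma\subset\Gamma$ containing generators for the stabilizer of each $b\in\mathcal{B}$, and an element taking $b$ to $b'$ whenever $b,b'\in\mathcal{B}$ lie in the same orbit. Then:
\begin{itemize}
\item[$(*)$] if $a\in g\mathcal{B}\cap g'\mathcal{B}$, there is a sequence $g=g_{0},\dots,g_{m}=g'$ with $g_{j+1}\in g_{j}\Sigma$ and $a\in g_{j}\mathcal{B}$ for all $j$.
\end{itemize}
By Step 1 there is a finite connected set $H\subseteq X^{K}$ containing $x$ and $\Sigma x$. Choose $R$ larger than $1+d_{K}(v,b)$ for all $v\in H$ and $b\in\mathcal{B}$. If $g\mathcal{B}$ contains a curve at distance at least $R$ from $e$, then $gH\subseteq X^{e}$. This is because the projection to $K$ of a curve missing $e$ is within distance $1$ of $e$.

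Now suppose $gx$ and $g'x$ are at distance at least $R$ from $e$. By Wright's theorem they are joined in $\comp{K}$ by a path of curves with the same property. Cover its edges by translates of $\mathcal{B}$ and apply $(*)$ at its vertices. We obtain $g=g_{0},\dots,g_{m}=g'$ with $g_{j}H\subseteq X^{e}$ and $g_{j+1}x\in g_{j}H$. So $gx$ and $g'x$ are joined in $X^{e}$.

\medskip\noindent\emph{Step 3: both $x$ and $x'$ lie in that component.}
Let $y$ be $x$ or $x'$. Choose $f\in\Gamma$ with $d_{K}(y,fx)\geq R+d_{K}(y,e)$, and a path in $X^{K}$ from $y$ to $fx$. Cut $K$ along $y$ and consider the pieces that contain a curve; they contain all the $P_{D}$. The curve $e$ meets each of these pieces, because it crosses $y$. Every vertex of the path other than $y$ meets at least one of them. Bending in these pieces gives $g\in\Gamma$ that fixes $y$ and takes the whole path into $X^{e}$. The new path ends at $gfx$, and
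\[
d_{K}(gfx,e)\geq d_{K}(fx,y)-d_{K}(y,e)\geq R.\qedhere
\]
\end{proof}

\section{Proof of main results.}

Throughout this section $X$ and $X'$ are admissible graphs of curves on $S$ and $S'$.

\subsection{Injectivity.}

\begin{Lema}\label{L:detect}
If $S$ has genus at least $3$, a curve is determined by the set of nonseparating curves that miss it. In any genus, it is determined by the set of all curves that miss it.
\end{Lema}
\begin{proof}
Let $x\neq x_{1}$. Then $x_{1}$ meets a side of $x$, which gives the second claim. For the first, one of the two curves meets a side of positive genus of the other. Indeed, if $x_{1}$ meets no such side of $x$, it is a curve in a planar side of $x$, and then $x$ is a curve in a side of $x_{1}$ of positive genus. Bending a nonseparating curve in that side gives one that misses one of $x,x_{1}$ and crosses the other.
\end{proof}

\begin{Prop}\label{P:inj}
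Suppose that $S$ has genus at least $3$ or that all curves are vertices of $X$. Then a mapping class fixing every vertex of $X$ is trivial.
\end{Prop}
\begin{proof}
It preserves each $X_{c}$, so it fixes every full curve. By lemmas \ref{L:full} and \ref{L:detect} it fixes every curve, and theorem \ref{T:HMV} applies.
\end{proof}

\subsection{Rigidity.}

The next theorem is the central step. In this subsection the genus is arbitrary.

\begin{Teo}\label{T:max}
If $c$ is full, then $X_{c}$ is a maximal proper closed subset of $X$. That is, $\acl(X_{c}\cup\{y\})=X$ for every $y\in X^{c}$.
\end{Teo}
\begin{proof}
Put $B=\acl(X_{c}\cup\{y\})$ and suppose that $B\neq X$.

\medskip\noindent\emph{Step 1: there are a vertex $x\notin B$ and a curve $a$ that is crossed by every conjugate of $x$ over $B$.}
The set $X\setminus\{c\}$ is the union of the sets $X^{b}$ over the curves $b$ missing $c$. Any two of these intersect, so $X\setminus\{c\}$ is connected by theorem \ref{T:conn}. Choose $x\notin B$ as close as possible to $X_{c}\setminus\{c\}$ in this graph, and let $z\neq c$ be a neighbour of $x$ that is closer.

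The vertex $z$ meets a side of $c$, and $x$ meets that side because it crosses $c$. By bending and (A2), there is a power $g$ of the twist about a curve $a$ in that side such that $gz$ is not adjacent to $x$. Since $g$ preserves $X\setminus\{c\}$ and $X_{c}$, the vertex $gz$ is as close to $X_{c}\setminus\{c\}$ as $z$ is. So $z$ and $gz$ both lie in $B$. A conjugate of $x$ over $B$ is therefore adjacent to $z$ and not to $gz$. It cannot be fixed by $g$, so it crosses $a$.

\medskip
Let $K$ be a principal subsurface such that $a,c,x,y$ are curves in $K$. Let $\Gamma$ be the group generated by the twists about curves in the components of $S\setminus K$. It fixes every curve in $K$, so it preserves $B$. By Zorn's lemma and (M1), there is a maximal $\Gamma$-invariant set $Z\supseteq B$ with $x\notin\acl(Z)$. Then $Z$ is closed. Put $U=X\setminus Z$. By maximality and (M1), for each $p\in U$ there are $g_{1},\dots,g_{m}\in\Gamma$ with
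\begin{equation}\label{E:alg}
x\in\acl(Z\cup\{g_{1}p,\dots,g_{m}p\}).
\end{equation}
From now on \emph{conjugate} means conjugate of $x$ over $Z$. The group $\Gamma$ permutes the conjugates, because it fixes $x$ and preserves $Z$.

\medskip\noindent\emph{Step 2: there is a curve $e$ such that no edge joins $U$ to $Z\cap X^{e}$.}
Suppose first that no conjugate crosses $\partial K$. Since conjugates cross $a$, they are sequences of curves in $K$. By (M2) there is an elementary embedding $\varphi$ fixing $Z$ with $\varphi(x)\notin X$. By lemma \ref{L:tw}(2), $\varphi(x)$ lies in a twisting set $C$ along a curve $e$ in $K$. Let $p\in U$ be adjacent to $z\in Z$. By (\ref{E:alg}) and (\ref{E:spread}), some $\varphi(g_{j}p)$ lies in $C$. It is adjacent to $\varphi(g_{j}z)=g_{j}z$, so $g_{j}z$ misses $e$. As $g_{j}$ fixes $e$, the vertex $z$ misses $e$.

Suppose now that a conjugate $u$ crosses the boundary of a component $D$ of $S\setminus K$. By (S1), applied to a finite type subsurface of $D$ containing $\partial D$, it crosses some curve $b$ in $D$. We claim that no vertex of $Z$ that meets $D$ has a neighbour in $U$. Any curve in $D$ can then serve as $e$.

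Assume that $p\in U$ is adjacent to a vertex $z\in Z$ meeting $D$, and take $g_{1},\dots,g_{m}$ as in (\ref{E:alg}). Every $g_{j}z$ meets $D$, so some curve $d$ in $D$ crosses $b$ and all the $g_{j}z$. By (S4), one of the conjugates $u$ and $T_{b}u$ crosses $d$. Its images under the powers of $T_{d}$ are also conjugates, and among them $d_{d}(b,\cdot)$ exceeds any given bound. Enumerate the formulas over $Z$ satisfied by $x$. For each $n$ we can thus choose a vertex $u'_{n}$ that satisfies the first $n$ formulas, crosses $d$, and has $d_{d}(b,u'_{n})>n$. Then $u'=(u'_{n})$ is a conjugate, and by lemma \ref{L:tw}(1) it lies in a twisting set $C$ along $d$. Take an elementary embedding $\varphi$ fixing $Z$ with $\varphi(x)=u'$. By (\ref{E:spread}), some $\varphi(g_{j}p)$ lies in $C$. Its neighbour $g_{j}z$ must then miss $d$, a contradiction.

\medskip\noindent\emph{Step 3: $N(x)\subseteq Z$.}
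By Step 2 and theorem \ref{T:conn}, $X^{e}$ is contained in $U$ or in $Z$. In the first case $X_{c}\subseteq X_{e}$, so $e=c$ by fullness. This is impossible, since $y\in Z\cap X^{c}$. Therefore $X^{e}\subseteq Z$. By Step 2 again, every $v\in U$ \emph{hides} $e$, in the sense that $v$ and all its neighbours miss $e$. Bending shows that if $v$ hides $e$, then $e$ meets no side of $v$ that is met by a neighbour of $v$.

Suppose a neighbour $w$ of $x$ lies in $U$, so that both hide $e$. If $w$ crosses $x$, it meets every side of $x$ containing a curve. This forces $e=x$, which $w$ crosses. If $w$ misses $x$, it is a curve in a side $R$ of $x$, and $e$ does not meet $R$. Then $e$ is either $x$ or a curve in the other side of $x$. In both cases $e$ meets the side of $w$ that contains its neighbour $x$. Each alternative is a contradiction.

\medskip\noindent\emph{Step 4: every conjugate $u\neq x$ satisfies $N(x)\subsetneq N(u)$ in $X^{*}$.}
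By Step 3, $u$ is adjacent to every neighbour of $x$ in $X$. Let $R$ be a side of $x$ met by a neighbour, and let $b$ be a curve in $R$. By bending, some $w\in N(x)$ crosses $b$. Also $T_{b}^{2k+1}w\in N(x)$. So (S4) and (A2) give $(2k+1)\,i(b,u_{n})\leq 2k$ for most $n$. Hence $u$ crosses no curve in $R$.

By (S1), it follows that for most $n$ the curve $u_{n}$ does not meet any given finite type subsurface of $R$. In particular it does not cross $x$. Nor is it a curve in $R$, because it crosses $a$. So $x$ has a second side $Q$, and $u_{n}$ is a curve in $Q$ for most $n$. The same argument, applied to $Q$, shows that $Q$ is a hole.

By (A3), $N(x)\subseteq N(u_{n})$ for most $n$. The inclusion is strict. Indeed, $x$ and its neighbours are curves in the same side of $u_{n}$. Bending in that side gives a neighbour of $u_{n}$ that crosses $x$. It meets $Q$, so it is not a neighbour of $x$.

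\medskip\noindent\emph{Conclusion.}
By (M2) there is a conjugate $u\neq x$. For each formula $\theta$ over $Z$ satisfied by $x$, Step 4 shows that $u$ satisfies the following first order formula in the variable $t$:
\[
\exists v\ \big(\theta(v)\ \text{ and }\ N(v)\subsetneq N(t)\big).
\]
Hence $x$ satisfies it too. By saturation there is a conjugate $v$ with $N(v)\subsetneq N(x)$. This contradicts Step 4.
\end{proof}

\begin{Teo}\label{T:induced}
Every isomorphism $h:X\to X'$ induces an isomorphism $h_{*}:\full{X}\to\full{X'}$ such that $h(X_{c})=X'_{h_{*}c}$ for all full curves $c$.
\end{Teo}
\begin{proof}
Let $c$ be full, put $T=T_{c}$, and take $x\in X^{c}$. By theorem \ref{T:max} there is a finite set $A\subseteq X_{c}$ with $Tx\in\acl(A\cup\{x\})$. Since $T$ fixes $A$, we have $T^{n+1}x\in\acl(A\cup\{T^{n}x\})$ for all $n$. So all the vertices $T^{n}x$ with $n\geq0$ lie in $\acl(A\cup\{x\})$. By (M1) and lemma \ref{L:closed}, the distinct vertices $u_{n}=h(T^{n}x)$ are curves in a fixed finite type subsurface of $S'$. By lemma \ref{L:tw}(2), $u=(u_{n})$ lies in a twisting set $C\subseteq X'^{*}$ along a curve $e$ that crosses some $u_{m}$.

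The map $\varphi(v)=(hT^{n}h^{-1}v)_{n}$ is an elementary embedding $X'\to X'^{*}$. It fixes $h(X_{c})$ pointwise and sends $h(x)$ to $u$. For every $y\in X^{c}$, theorem \ref{T:max} gives $h(x)\in\acl(h(X_{c})\cup\{h(y)\})$. Hence, by (\ref{E:spread}),
\begin{equation}\label{E:all}
\varphi(h(y))\in C\qquad\text{for all }y\in X^{c}.
\end{equation}
A vertex of $h(X_{c})$ adjacent to $h(y)$ is also adjacent to $\varphi(h(y))$, so it misses $e$. Thus no edge joins $h(X^{c})$ to $h(X_{c})\cap X'^{e}$. The set $X'^{e}$ is connected and contains $u_{m}\in h(X^{c})$, so it lies in $h(X^{c})$. Equivalently, $h(X_{c})\subseteq X'_{e}$. As $h(X_{c})$ is a maximal proper closed set, $h(X_{c})=X'_{e}$.

If $X'_{e}\subseteq X'_{e_{1}}$, then equality holds by maximality, and $e_{1}=e$ by lemma \ref{L:full}(2). So $e$ is full and uniquely determined. Put $h_{*}c=e$. The same construction for $h^{-1}$ gives the inverse of $h_{*}$.

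Let $b\neq c$ be a full curve missing $c$. By fullness there is $y\in X_{b}\cap X^{c}$. All the vertices $T^{n}y$ lie in $X_{b}$, so $h_{*}b$ misses every term of $\varphi(h(y))$. By (\ref{E:all}) and definition \ref{D:tw}(ii), $h_{*}b$ misses $e$. Therefore $h_{*}$ preserves disjointness, and so does its inverse.
\end{proof}

\subsection{Surjectivity.}

\subsubsection{Proof of theorem \ref{T:anygenus}.}

Let $h:X\to X'$ be an isomorphism. All curves are full, so $h_{*}$ is an isomorphism $\comp{S}\to\comp{S'}$. By theorem \ref{T:HMV} it is induced by a homeomorphism $f$. A vertex $x$ misses a curve $c$ if and only if $h(x)$ misses $f(c)$. So $h(x)=f(x)$ by lemma \ref{L:detect}. Uniqueness is proposition \ref{P:inj}. \qed

\subsubsection{Nonseparating curves.}

From now on $S$ and $S'$ have genus at least $3$. Let $\mathcal{F}$ be a set of curves that is invariant under twists and contains all nonseparating curves. For crossing $b,c\in\mathcal{F}$, let $S(b,c)$ be the subsurface they fill, and put
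\[
L(b,c)=\{a\in\mathcal{F}: a\text{ misses }b\text{ and }c\},\qquad
\widehat{L}(b,c)=\{a\in\mathcal{F}: a\text{ misses all of }L(b,c)\}.
\]
The set $\widehat{L}(b,c)$ contains every element of $\mathcal{F}$ lying in $S(b,c)$. The set $\partial(b,c)=L(b,c)\cap\widehat{L}(b,c)$ consists of the boundary curves of $S(b,c)$ that belong to $\mathcal{F}$. Indeed, any other element of $L(b,c)$ is a curve in a complementary component, where it crosses a twist image of itself.

\begin{Lema}\label{L:nonsep}
A curve $c\in\mathcal{F}$ is nonseparating if and only if both of the following hold.
\begin{enumerate}
\item The link of $c$ in the disjointness graph of $\mathcal{F}$ is not a join of two nonempty subgraphs.
\item Some $b\in\mathcal{F}$ crosses $c$ and satisfies $|\partial(b_{1},c)|\geq3$ for every $b_{1}\in\widehat{L}(b,c)$ crossing $c$.
\end{enumerate}
\end{Lema}
\begin{proof}
Let $c$ be nonseparating. Any two curves in its link are crossed by a nonseparating curve in its link, which gives (1). Since the genus is at least $3$, $c$ is a curve in a four-holed sphere $V$ with connected complement. The four boundary curves of $V$ are distinct and nonseparating. Let $b$ be another curve in $V$. Every $b_{1}\in\widehat{L}(b,c)$ misses $\partial V$. If it crosses $c$, then $S(b_{1},c)=V$ and $|\partial(b_{1},c)|=4$.

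Let $c$ be separating. If each side contains an element of $\mathcal{F}$, then (1) fails. Otherwise let $Y$ be a side that contains none, and let $b\in\mathcal{F}$ cross $c$. Joining one arc of $b$ from each side of $c$ gives a curve $a$ in $S(b,c)$ with $i(a,c)=2$. Then $b_{1}=T_{a}c$ lies in $\widehat{L}(b,c)$, and $S(b_{1},c)=S(a,c)$ is a four-holed sphere. Two of its holes are punctures or curves in $Y$. So $|\partial(b_{1},c)|\leq2$, and (2) fails.
\end{proof}

By this lemma and lemma \ref{L:full}(1), the map $h_{*}$ of theorem \ref{T:induced} restricts to an isomorphism $\nons{S}\to\nons{S'}$. It remains to see that such maps are geometric. We follow the classical route \cite{Iv1,Ir,Sch}, with the changes needed for planar ends.

\begin{Prop}\label{P:nons}
Every isomorphism $\psi:\nons{S}\to\nons{S'}$ is induced by a homeomorphism.
\end{Prop}
\begin{proof}
We take $\mathcal{F}$ to be the set of nonseparating curves, and write $a'=\psi(a)$. Two curves are \emph{dual} if they intersect once.

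\medskip\noindent\emph{Step 1: $\psi$ preserves duality.}
If $S(b,c)$ is a one-holed torus, its complement is connected and has positive genus. Then $\widehat{L}(b,c)$ is the set of curves in the torus, and any two of them cross. Otherwise $\widehat{L}(b,c)$ contains a curve other than $c$ that misses $c$. For if $c$ separates $S(b,c)$, some boundary curve of $S(b,c)$ is nonseparating. If it does not, then $S(b,c)$ has positive genus and contains a second nonseparating curve missing $c$. So $\psi$ preserves pairs filling a one-holed torus, and it maps the curves in such a torus onto the curves in another.

We claim that $b$ and $c$ are dual if and only if $S(b,c)$ is a one-holed torus and, for some $b_{2}\neq b$ missing $b$, so is $S(b_{2},c)$. Necessity is clear. For sufficiency, cut along $c$. The arcs of $b$ are all parallel, and so are those of $b_{2}$. The two families are not parallel to each other, as otherwise the tori would coincide. Hence the arcs of $b$ form a band whose two ends are intervals of $c$ containing no point of $b_{2}$. Each interval runs between two points of $b\cap c$ and contains all of $b\cap c$, and $b_{2}\cap c\neq\emptyset$. So the two intervals coincide. As $S$ is orientable, each arc of the band closes up by itself, and $i(b,c)=1$.

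\medskip\noindent\emph{Step 2: there is $\varepsilon=\pm1$ with $\psi(T_{a}v)=T_{a'}^{\varepsilon}v'$ for all nonseparating $a$ and $v$.}
On each one-holed torus, $\psi$ is an isomorphism of Farey graphs. So the formula holds for the curves in that torus, with a sign that depends on the torus. If $b$ and $b_{2}$ are disjoint and both dual to $a$, then $S(a,b)$ and $S(a,b_{2})$ have the same sign. This is because $T_{a}b$ misses $T_{a}b_{2}$, whereas $T_{a'}b'$ crosses $T_{a'}^{-1}b_{2}'$ by (S4).

Let $K$ be a principal subsurface of genus at least $3$. Up to boundary twists, its pure mapping class group is generated by the twists about a finite set $\mathcal{S}$ of nonseparating curves that intersect pairwise at most once, in the pattern of a tree \cite[\S4.4]{FM}. Let $w$ be a word in these twists. By the previous paragraph, all dual pairs in $w\mathcal{S}$ have the same sign. The systems $w\mathcal{S}$ and $wT_{s}^{\pm1}\mathcal{S}$ contain dual pairs filling the same torus, so this sign $\varepsilon$ does not depend on $w$. Therefore
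\[
\psi(wT_{s}^{\pm1}t)=\psi(T_{ws}^{\pm1}wt)=T_{\psi(ws)}^{\pm\varepsilon}\,\psi(wt)\qquad(s,t\in\mathcal{S}).
\]
By induction on length, $\psi(wt)=w't'$, where $w'$ is obtained from $w$ by replacing each $T_{s}$ by $T_{s'}^{\varepsilon}$. Every nonseparating curve in $K$ has the form $wt$, and $T_{ws}=wT_{s}w^{-1}$. So the formula holds for all $a$ and $v$ in $K$. The sign is the same for nested choices of $K$, which proves Step 2.

\medskip
Reversing the orientation of $S'$ if necessary, assume that $\varepsilon=1$. Let $G$ and $G'$ be the groups generated by nonseparating twists in $S$ and $S'$. They act faithfully on nonseparating curves, by lemma \ref{L:detect} and theorem \ref{T:HMV}. So conjugation by $\psi$ is an isomorphism $\Phi:G\to G'$ with $\Phi(T_{a})=T_{a'}$.

\medskip\noindent\emph{Step 3: every twist $T_{e}$ lies in $G$, and $\Phi(T_{e})$ is a twist.}
Let $e$ be separating. One of its sides has genus at least $2$. That side contains a three-holed torus bounded by $e$ and by nonseparating curves $\beta_{1},\beta_{2}$, which may coincide. This torus is a regular neighbourhood of three disjoint curves $a_{1},a_{2},a_{3}$ and a curve $b$ dual to each of them. The star relation \cite{Ge} reads
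\[
(T_{a_{1}}T_{a_{2}}T_{a_{3}}T_{b})^{3}=T_{e}T_{\beta_{1}}T_{\beta_{2}},
\]
so $T_{e}\in G$. By Step 1, a regular neighbourhood of $a_{1}'\cup a_{2}'\cup a_{3}'\cup b'$ is also a three-holed torus. Call its boundary components $\gamma_{1},\gamma_{2},\gamma_{3}$; some of them may be inessential. They miss $\beta_{1}'$ and $\beta_{2}'$, and
\[
\Phi(T_{e})=T_{\gamma_{1}}T_{\gamma_{2}}T_{\gamma_{3}}T_{\beta_{1}'}^{-1}T_{\beta_{2}'}^{-1}.
\]
After cancellation, this is a nontrivial multitwist whose exponents add up to at most $1$, and only nonseparating curves can have negative exponents.

Suppose a nonseparating curve $m'=\psi(m)$ has nonzero exponent. Then $T_{m}$ commutes with $T_{e}$, so $m$ is a curve in a side of $e$. Some nonseparating curve $a$ in that side crosses $m$. But $T_{a'}$ commutes with $\Phi(T_{e})$, so $a'$ misses $m'$, a contradiction. Hence all exponents are positive, and $\Phi(T_{e})$ is a single twist.

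\medskip
Step 3 applies to $\Phi^{-1}$ as well. Two twists commute exactly when their curves miss each other. So $\Phi$ gives an isomorphism $\comp{S}\to\comp{S'}$ extending $\psi$, and theorem \ref{T:HMV} completes the proof.
\end{proof}

\subsubsection{Proof of theorems \ref{T:cocompact} and \ref{T:main}.}

Let $h:X\to X'$ be an isomorphism. By theorem \ref{T:induced}, lemma \ref{L:nonsep} and proposition \ref{P:nons}, there is a homeomorphism $f:S\to S'$ with $h(X_{c})=X'_{f(c)}$ for all nonseparating $c$. For every vertex $x$, the curves $h(x)$ and $f(x)$ are then missed by the same nonseparating curves. By lemma \ref{L:detect} they are equal. Uniqueness is proposition \ref{P:inj}. This proves theorem \ref{T:main}.

A graph as in theorem \ref{T:cocompact} satisfies (A2), and it satisfies (A3) by lemma \ref{L:adm}. So theorem \ref{T:cocompact} is the case $X=X'$. \qed

\medskip\noindent\textbf{Proof of corollary \ref{C:examples}.}
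The graphs $\nons{S}$ and $\gs{S}$ are connected, because the corresponding graphs of a principal subsurface of genus at least $3$ are \cite[\S4.1]{FM}. The $k$-curve graph is connected because it contains $\comp{S}$. All the graphs listed are therefore admissible by lemma \ref{L:adm}. Parts (1) and (2) follow from theorem \ref{T:main}, and part (3) from theorem \ref{T:anygenus}. In part (4), $\MCG{S}$ is transitive on curves, so every curve is a vertex and theorem \ref{T:anygenus} applies again. \qed

\section{Counterexamples}\label{S:counter}

Neither (A1) nor (A2) can be removed from theorem \ref{T:main}.

\begin{Lema}
Let $S$ have genus at least $3$. There are $\MCG{S}$-invariant graphs of curves $X_{1}$ and $X_{2}$, each with an automorphism not induced by a homeomorphism, such that $X_{1}$ satisfies (A2) and (A3), and $X_{2}$ satisfies (A1) and (A3).
\end{Lema}
\begin{proof}
The vertices of both graphs are the nonseparating curves. In $X_{1}$, join two of them if they are disjoint and have the same class in $H_{1}(S;\mathbb{Z}/2)$. In $X_{2}$, join them if their intersection number is odd. The graph $X_{2}$ is connected because it contains $\gs{S}$. Neither graph has a hole.

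Let $a$ be a separating curve. Let $x$ and $y$ be vertices that cross $a$ and have different classes in $H_{1}(S;\mathbb{Z}/2)$. Apply $T_{a}^{n}$ to the vertices in the class of $x$, and fix all other vertices. Since $T_{a}$ acts trivially on homology, this is an automorphism of both graphs. For large $n$ it changes $i(x,y)$, by (S4), so it is not induced by a homeomorphism.
\end{proof}

Condition (A3) is used only in Step 4 of the proof of theorem \ref{T:max}. The hypothesis on the genus is used only to find full curves and to pass from them to all curves. We do not know whether either is needed.

\begin{Conj}
Every isomorphism between connected graphs of curves that satisfy (A2), on surfaces of infinite type, is induced by a homeomorphism.
\end{Conj}

\begin{thebibliography}{HMV}

\bibitem[AAC]{AAC} S. Agrawal, T. Aougab, Y. Chandran, M. Loving, J. R. Oakley, R. Shapiro and Y. Xiao, \emph{Automorphisms of the $k$-curve graph}, arXiv:1912.07666.

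\bibitem[BDR]{BDR} J. Bavard, S. Dowdall and K. Rafi, \emph{Isomorphisms between big mapping class groups}, Int. Math. Res. Not. (2020); arXiv:1708.08383.

\bibitem[BG]{BG} E. A. Bering IV and J. Gaster, \emph{The random graph embeds in the curve graph of any infinite genus surface}, New York J. Math. 23 (2017).

\bibitem[BM]{BM} T. Brendle and D. Margalit, \emph{Normal subgroups of mapping class groups and the metaconjecture of Ivanov}, J. Amer. Math. Soc. 32 (2019).

\bibitem[DKN]{DKN} V. Disarlo, T. Koberda and J. de la Nuez Gonz\'alez, \emph{The model theory of the curve graph}, arXiv:2008.10490.

\bibitem[DFV]{DFV} M. G. Durham, F. Fanoni and N. G. Vlamis, \emph{Graphs of curves on infinite-type surfaces with mapping class group actions}, Ann. Inst. Fourier 68 (2018).

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

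\bibitem[Ge]{Ge} S. Gervais, \emph{A finite presentation of the mapping class group of a punctured surface}, Topology 40 (2001).

\bibitem[HMV]{HMV} J. Hern\'andez Hern\'andez, I. Morales and F. Valdez, \emph{Isomorphisms between curve graphs of infinite-type surfaces are geometric}, Rocky Mountain J. Math. 48 (2018); arXiv:1706.03697.

\bibitem[HV]{HV} J. Hern\'andez Hern\'andez and F. Valdez, \emph{Automorphism groups of simplicial complexes of infinite type surfaces}, arXiv:1402.3275.

\bibitem[Ir]{Ir} E. Irmak, \emph{Complexes of nonseparating curves and mapping class groups}, Michigan Math. J. 54 (2006).

\bibitem[Iv1]{Iv1} N. V. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Int. Math. Res. Not. (1997).

\bibitem[Iv2]{Iv2} N. V. Ivanov, \emph{Fifteen problems about the mapping class groups}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

\bibitem[LP]{LP} C. Labru\`ere and L. Paris, \emph{Presentations for the punctured mapping class groups in terms of Artin groups}, Algebr. Geom. Topol. 1 (2001).

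\bibitem[Ma]{Ma} D. Marker, \emph{Model theory: an introduction}, Springer, 2002.

\bibitem[MM]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[Mc1]{Mc1} A. McLeay, \emph{Geometric normal subgroups in mapping class groups of punctured surfaces}, arXiv:1810.00742.

\bibitem[Mc2]{Mc2} A. McLeay, \emph{The mapping class group of the Cantor tree has only geometric normal subgroups}, arXiv:2002.06970.

\bibitem[Pu]{Pu} A. Putman, \emph{A note on the connectivity of certain complexes associated to surfaces}, Enseign. Math. 54 (2008).

\bibitem[RS]{RS} K. Rafi and S. Schleimer, \emph{Curve complexes are rigid}, Duke Math. J. 158 (2011).

\bibitem[SC1]{SC1} A. Schaffer-Cohen, \emph{Automorphisms of the loop and arc graph of an infinite-type surface}, arXiv:1912.06774.

\bibitem[SC2]{SC2} A. Schaffer-Cohen, \emph{Graphs of curves and arcs quasi-isometric to big mapping class groups}, arXiv:2006.14760.

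\bibitem[Sch]{Sch} P. Schmutz Schaller, \emph{Mapping class groups of hyperbolic surfaces and automorphism groups of graphs}, Compositio Math. 122 (2000).

\bibitem[Wa]{Wa} Y. Watanabe, \emph{Intersection numbers in the curve graph with a uniform constant}, arXiv:1502.06367.

\bibitem[Wr]{Wr} A. Wright, \emph{Spheres in the curve graph and linear connectivity of the Gromov boundary}, arXiv:2304.03004.

\end{thebibliography}

\end{document}
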